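\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{tm}{Theorem}[section]
\newtheorem{pr}[tm]{Proposition}
\newtheorem{lem}[tm]{Lemma}
\newtheorem{cor}[tm]{Corollary}
\theoremstyle{remark}
\newtheorem{re}[tm]{Remark}
\newtheorem{ex}[tm]{Example}
\numberwithin{equation}{section}

\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\fa}{\mathfrak a}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}
\title{\bf Residue forms and the size\\ of intersection cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
{\footnotesize\noindent\hfil Math. Sub. Class.: 14F43, 14C20, 14F10, 13A35\par}

\section{Introduction}

We prove that the canonical sheaf of a normal projective variety bounds its
intersection complex. The bound is linear, and its constant is optimal in
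every dimension. We project the variety onto a singular hypersurface and count
forms with poles along it, first over $\CC$ and then modulo a large prime. For
smooth varieties the method also bounds the volume of an adjoint divisor by
the number of its sections, and it produces holomorphic forms of the top
degree.

\medskip
Let $X\subset P=\PP^{n+1}$, $n\ge1$, be an irreducible complex hypersurface.
The residues of forms with a first order pole along $X$ make up the last term
of the exact sequence
$$0\longrightarrow\omega_P\longrightarrow\omega_P(X)
\xrightarrow{\ \Res\ }\omega_X\longrightarrow0\,.$$
Weber \cite{We} showed that a residue is square-integrable exactly when it
extends holomorphically to a resolution of $X$. He also showed that such forms
lift canonically to a direct summand of the intersection cohomology $IH^n(X)$;
compare Koll\'ar \cite{Ko}. For a curve this summand is one half of $IH^1(X)$.
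In higher dimensions it is only the extreme piece of the Hodge decomposition.
This leaves two questions.
\begin{itemize}
\item Can the rest of intersection cohomology be much larger than the supply
of residue forms?
\item How positive must the canonical class be to force the existence of a
holomorphic $n$-form?
\end{itemize}
A polarization has to enter both answers. Blowing up raises Betti numbers and
preserves the geometric genus $p_g$. The product of a Godeaux surface and a
curve has $p_g=0$, although its canonical volume can be arbitrarily large.

For a normal variety $Y$ let $\omega_Y=\cO(K_Y)$ be the sheaf of top-degree
forms which are regular on the smooth locus. We write $\dim IH^*(Y)$ for the
sum of all the intersection Betti numbers.

\begin{tm}\label{main}
Let $Y$ be a normal complex projective variety of dimension $n$ and let $H$ be
a very ample divisor. Then
$$\dim IH^*(Y)\ \le\ (n+1)!\;h^0\big(Y,K_Y+(n+1)H\big)\,.$$
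The constant $(n+1)!$ cannot be replaced by a smaller one.
\end{tm}

For smooth $Y$ the number $h^0(K_Y+(n+1)H)$ is, up to sign, the value of the
Hilbert polynomial at $-n-1$. Thus the Hilbert polynomial bounds all the Betti
and Hodge numbers linearly. In terms of general linear sections $Y_i$ of
dimension $i$ we obtain (Corollary \ref{genera})
$$\dim IH^*(Y)\ \le\ (n+1)!\,\Big(h^0(K_Y)+
\sum_{i=0}^{n-1}\binom{n+1}{i+1}h^0(K_{Y_i})\Big)\,.$$
For rational singularities $h^0(K_Y)=p_g(Y)$. So, up to the contribution of
the sections, Weber's summand occupies at least the fraction $1/(n+1)!$ of
intersection cohomology.

The second result allows arbitrary singularities and counts only the
square-integrable residues. Let $\delta_0,\dots,\delta_n$ be the polar degrees
of $X$ (see \S\ref{polar}). The first is the degree of $X$ and the last is its
class. Let $a_j$ be the Eulerian number which counts the permutations of $n+1$
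letters with $j-1$ descents. Thus $a_1+\dots+a_{n+1}=(n+1)!$ and $a_{n+1}=1$.

\begin{tm}\label{plucker}
Let $\widetilde X$ be a resolution of an irreducible hypersurface
$X\subset\PP^{n+1}$, and let $H$ be the pull-back of a hyperplane. Then
$$\sum_{i=0}^n\binom ni\delta_i\ \le\
\sum_{j=1}^{n+1}a_j\,h^0(K_{\widetilde X}+jH)\,.$$
Equality holds for every smooth hypersurface.
\end{tm}

For $n=1$ this is Pl\"ucker's inequality $\delta_1\le 2g-2+2\delta_0$. General
projections preserve polar degrees \cite{Pi}, so the inequality holds in any
codimension.

A twisted form of Theorem \ref{plucker} leads to an answer to the second
question.

\begin{tm}\label{volume}
For each $n$ there are constants $C_n$ and $C_n'$ with the following
properties. Let $Y$ be a smooth complex projective variety of dimension $n$,
let $H$ be very ample, and let $D$ be a nef divisor.
\begin{enumerate}
\item The divisor $M=K_Y+(n+1)H+D$ satisfies $M^n\le C_n\,h^0(M)$.
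\item If $l\ge0$ is an integer and $K_Y+D-C'_n(l+1)H$ is pseudo-effective, then
$$h^0(K_Y+D-lH)\ \ge\ \frac{\vol(K_Y+D)}{2C_n}\ >\ 0\,.$$
\end{enumerate}
In particular, if $K_Y-2C'_nH$ is pseudo-effective, then
$p_g(Y)\ge\vol(K_Y)/2C_n$ and the canonical map of $Y$ is birational onto its
image.
\end{tm}

The first part reverses, up to a constant, the classical inequality
$h^0(M)\le M^n+n$ for big base point free divisors; see \cite{YZ} for finer
upper bounds on $h^0$. The second part gives sections of divisors to which
Kodaira vanishing does not apply.

The usual bounds for Betti numbers are polynomial in a degree. Such are the
estimate of Milnor \cite{Mi}, the asymptotically sharp bounds of Zak \cite{Za}
for smooth varieties, and the recent bounds of Pan, Zhang and Zhang \cite{PZZ}
for hypersurfaces in a singular variety. Zak also finds the limiting ratios of
Betti, Hodge and Chern numbers for varieties which are extremal in their
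degree. Theorem \ref{main} compares Betti numbers with genera for every
variety, however far from extremal. For smooth surfaces and threefolds one can
approach such a comparison through Riemann--Roch and the standard inequalities
between Chern classes. For $n\ge4$ we know of no earlier linear bound with any
constant, even for smooth varieties; see Example \ref{schur}.

The idea of the proof of Theorem \ref{main} is the following. A general
projection $X=\{s=0\}$ of $Y$ looks like $uv=0$ in codimension one. The
$\cD$-module of intersection cohomology supplies many fractions $g/s^q$ with
$g\in(u^q,v^q)$. If $q=p$ is a prime, then modulo $p$ this ideal is the
Frobenius power of the adjoint ideal $(u,v)$. Poles of order $p$ are therefore
counted by poles of order one, that is, by residue forms.

The characteristic $p$ ingredients have their own history. The description of
the Cartier operator by Frobenius powers goes back to Fedder \cite{Fe}, and
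Blickle \cite{Bl} constructed the intersection cohomology module in
characteristic $p$ from a submodule of the canonical module. Dinh and H\`a
\cite{DH} use Frobenius powers to bound volumes on blow-ups by Eulerian
combinations of values of a Hilbert function. Our Lemma \ref{count} is a count
of the same kind. The work closest to Theorem \ref{plucker} concerns Durfee's
inequality $(n+1)!\,p_g\le\mu$ for an isolated hypersurface singularity. A
proof proposed by Du, which is described and developed further in \cite{GY},
compares a polar intersection number with a count of Frobenius coefficients.
Theorem \ref{plucker} is a global relative of those local statements. We do
not use them.

One question is not settled here. When the singularities of $Y$ are not
rational, Theorem \ref{main} may count forms which are not square-integrable.
We do not know whether the square-integrable ones suffice. Theorem
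\ref{plucker} proves this only for the main component of the characteristic
cycle of the intersection complex.

{\def\contentsname{\normalsize\sc Contents:}\tableofcontents}

\section{Residues and adjoint ideals}\label{adj}

Throughout the paper $N=n+1$ and $P=\PP^N$. We work over an algebraically
closed field $k$, which is $\CC$ unless we say otherwise. Let
$S=k[z_0,\dots,z_N]$, let $s\in S_d$ be irreducible, and set $X=\{s=0\}$ and
$s_i=\partial s/\partial z_i$. In the chart $z_0=1$ we call the coordinates
$x_1,\dots,x_N$ and write $dx=dx_1\wedge\dots\wedge dx_N$. If $i\ge1$ and
$s_i\ne0$, then
\begin{equation}\label{res}
\Res\Big(\frac{g\,dx}s\Big)=\pm\frac g{s_i}\,
dx_1\wedge\dots\wedge\widehat{dx_i}\wedge\dots\wedge dx_N\Big|_X\,.
\end{equation}

Let $\nu:Y\to X$ be a birational morphism from a normal projective variety,
and let $H$ be the pull-back of a hyperplane. For an effective Cartier divisor
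$Z$ on $Y$ we define an ideal sheaf $\fa_Z\subset\cO_P$. It consists of the
functions $g$ for which $\nu^*\Res(g\,dx/s)$ is a section of $\omega_Y(-Z)$.
It contains the ideal $(s)$ of $X$. When $Y$ is a resolution, $\fa_0$ is the
adjoint ideal of \cite{EL}. By \eqref{res} and the Euler relation, all the
derivatives $s_i$ belong to $\fa_0$.

For an ideal sheaf $\fa\supset(s)$ put
$$\lambda_\fa(j)=h^0\big(P,(\fa/(s))(d-N-1+j)\big)\,.$$
Since $\omega_P(X)=\cO(d-N-1)$, taking residues gives
\begin{equation}\label{lambda}
\lambda_\fa(j)\le h^0(K_Y-Z+jH)\qquad\text{if }\ \fa\subset\fa_Z\,.
\end{equation}

Now start with a normal complex projective variety $Y$ of dimension $n$,
embedded by a very ample divisor $H$. A general linear projection to $P$ gives
a finite birational morphism $\nu:Y\to X$ onto a hypersurface. (If $Y$ is a
linear space, $X$ is a hyperplane.) Then $IH^*(Y)=IH^*(X)$, and likewise for
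general linear sections. Let $\Sigma$ be the reduced union of the
$(n-1)$-dimensional components of the singular locus of $X$, and let
$I_\Sigma\subset\cO_P$ be its ideal. We choose coordinates in which no
component of $\Sigma$ lies in $z_0=0$.

\begin{lem}\label{node}
There exist an affine scheme $U$, \'etale over the chart $z_0=1$, and
functions $u,v\in\cO(U)$ with the following properties: the image of $U$ meets
every component of $\Sigma$, the map $(u,v):U\to\mathbb A^2$ is smooth, and
$$s=uv\,,\qquad I_\Sigma\cO_U=(u,v)\,.$$
Moreover $I_\Sigma\subset\fa_0$.
\end{lem}

\begin{proof}
A general curve section of $Y$ is smooth, because $Y$ is normal. A general
plane section of $X$ is a general projection of such a curve, so it has only
nodes. Near a general point of a component of $\Sigma$ write $I_\Sigma=(x,y)$.
Then $s=\alpha x^2+\beta xy+\gamma y^2$. The discriminant
$\beta^2-4\alpha\gamma$ is a unit, since a transverse plane section is a node.
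After adjoining its square root and shrinking, we get $s=uv$ with
$(u,v)=(x,y)$ and $du\wedge dv$ nowhere zero. Let $U$ be the disjoint union of
these neighbourhoods, one for each component. It is empty if $\Sigma$ is.

For $g\in(u,v)$ the residue of $g\,dx/uv$ is regular on both branches. So for
$g\in I_\Sigma$ the form $\nu^*\Res(g\,dx/s)$ is regular outside the preimage
of a subset of codimension two in $X$. As $\nu$ is finite, it is a section of
$\omega_Y$.
\end{proof}

\section{Polar degrees and intersection cohomology}\label{polar}

Let $\Phi\subset P\times\check P$ be the incidence variety of points and
hyperplanes. It is the projectivized cotangent bundle of $P$. Denote the two
hyperplane classes by $h$ and $\check h$, and put
$$\zeta=h+\check h\,.$$
A proper irreducible subvariety $T\subset P$ has a conormal variety
$\Lambda_T\subset\Phi$ of dimension $n$. The polar degrees of $X$ are
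$\delta_i=\Lambda_X\cdot h^{n-i}\check h^i$.

The projectivized characteristic cycle of the intersection complex $IC_X$ is
an effective cycle
$$\Lambda=\sum_{T\subset X}m_T\Lambda_T\,,\qquad m_X=1\,.$$
Here $m_T$ is the dimension of the space of vanishing cycles of $IC_X$ at a
stratified Morse point on the stratum which is dense in $T$. By Kashiwara's
index theorem $\Lambda$ is also the projectivized characteristic cycle of the
corresponding $\cD$-module; see \cite{KS}, \cite{HTT}. We set
$$I\delta_i=\Lambda\cdot h^{n-i}\check h^i\ \ge0\,,\qquad
\Delta(X)=\Lambda\cdot\zeta^n=\sum_{i=0}^n\binom niI\delta_i\,.$$
Note that $I\delta_0=d$.

Let $X_i$ be a general linear section of $X$ of dimension $i$, and let
$\chi_i$ be the Euler characteristic of $IH^*(X_i)$. Put
$\chi_{-1}=\chi_{-2}=0$. The generalized Pl\"ucker formula (compare \cite{Er})
reads
\begin{equation}\label{class}
I\delta_i=(-1)^i(\chi_i-2\chi_{i-1}+\chi_{i-2})\,.
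\end{equation}
We recall the reason. Take a general flag of linear subspaces
$\Pi'\subset\Pi\subset P$ of dimensions $i-1$ and $i+1$. The pairs
$(x,\eta)\in\Phi$ with $x\in\Pi$ and $\eta\supset\Pi'$ form a subvariety of
class $h^{n-i}\check h^i$. As $\Phi$ is homogeneous, this subvariety meets
each $\Lambda_T$ transversally at general points. These points are the
stratified Morse points of the pencil with axis $\Pi'$ on $X_i=X\cap\Pi$.
Computing the Euler characteristic of the total space of the pencil in two
ways, we get $\chi_i+\chi_{i-2}=2\chi_{i-1}+(-1)^iI\delta_i$.

\begin{pr}\label{betti}
For $0\le m\le n$ we have $\dim IH^*(X_m)\le n+\Delta(X)$.
\end{pr}

\begin{proof}
For $m=0$ the left side is $d=I\delta_0$. Let $m\ge1$. For $0\le i\le m$ put
$$b_i=\dim IH^i(X_m)\,,\qquad v_i=\dim IH^i(X_i)-b_i\,,$$
and let both be zero for $i<0$. The weak Lefschetz theorem and Poincar\'e
duality for intersection cohomology \cite{GM} give $v_i\ge0$ and
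$$\chi_i=2\sum_{j<i}(-1)^jb_j+(-1)^i(b_i+v_i)\,.$$
Substituting this in \eqref{class} we find
$$I\delta_i=b_i-b_{i-2}+v_i+2v_{i-1}+v_{i-2}\ \ge\ b_i-b_{i-2}\,.$$
Since $b_0=1$, it follows that
$$\dim IH^*(X_m)=\sum_{i=0}^m(m+1-i)(b_i-b_{i-2})
\le m+1+\sum_{i=1}^m(m+1-i)\,I\delta_i\,.$$
It remains to note that $1\le I\delta_0$ and that $m+1-i\le\binom ni$ for
$1\le i\le m$.
\end{proof}

\section{Poles of high order}

Let $X$ be a general projection of a normal variety, and let $U,u,v$ be as in
Lemma \ref{node}. For $q\ge1$ define
$$W_q=\{\,g\in S_{qd}\ :\ g\in(u^q,v^q)\,\cO(U)\,\}\,.$$
The condition says that near a general double point the fraction $g/s^q$ is a
sum of two functions, each having a pole along one branch only.

\begin{pr}\label{many}
$\displaystyle\liminf_{q\to\infty}\ \frac{\dim W_q}{q^N}\ \ge\
\frac{\Delta(X)}{N!}\,.$
\end{pr}

\begin{proof}
Brylinski and Kashiwara \cite[\S8]{BK} constructed a simple holonomic
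$\cD_P$-submodule $\cL\subset\cO_P(*X)/\cO_P$ whose de Rham complex is $IC_X$,
up to a shift. It is the minimal extension of its restriction to the
complement of the singular locus. Put
$$\cL_0=\cL\cap\big(\cO_P(X)/\cO_P\big)\,,\qquad \cL_j=\cD_j\,\cL_0\,,$$
where $\cD_j$ is the sheaf of operators of order at most $j$. The sheaf
$\cL_0$ is coherent and nonzero, and $\cL$ is simple. So this is a good
filtration of $\cL$, and $\cL_{q-1}\subset\cO_P(qX)/\cO_P$.

Since $H^1(P,\cO_P)=0$, a global section of $\cL_{q-1}$ is represented by a
fraction $g/s^q$ with $g\in S_{qd}$. We claim that $g\in W_q$. Minimal
extension commutes with \'etale pull-back. Hence $\cL|_U$ has no nonzero
quotient supported on $u=v=0$, and it maps to zero in
$$\cO_U[1/uv]\big/\big(\cO_U[1/u]+\cO_U[1/v]\big)\,.$$
Thus $(uv)^tg\in(u^{q+t},v^{q+t})$ for some $t$. As $u,v$ is a regular
sequence, $g\in(u^q,v^q)$. This proves the claim, so
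$\dim W_q\ge h^0(\cL_{q-1})$.

The graded module $\bigoplus_j\cL_j/\cL_{j-1}$ defines a coherent sheaf
$\mathcal G$ on $\Phi$, whose $n$-dimensional cycle is $\Lambda$. The
tautological line bundle on $\Phi$, whose direct image is the tangent bundle
of $P$, has the ample class $\zeta$. For large $j$ we therefore have
$H^i(P,\cL_j/\cL_{j-1})=H^i(\Phi,\mathcal G(j\zeta))$. This group vanishes for
$i>0$. For $i=0$ its dimension is $\Delta(X)j^n/n!+O(j^{n-1})$. By the long
exact sequence, $h^0(\cL_j)-h^1(\cL_j)$ grows by this amount at the $j$-th
step. Summing over $j<q$ gives
$h^0(\cL_{q-1})\ge\Delta(X)q^N/N!-O(q^n)$.
\end{proof}

\section{Frobenius powers}\label{frob}

In this section $k$ has characteristic $p>0$. For an ideal $\fa$ let
$\fa^{[p]}$ be the ideal generated by the $p$-th powers of its elements. Let
$\mu_p(m)$ be the number of monomials of degree $m$ in $z_0,\dots,z_N$ with
all exponents less than $p$. Inclusion and exclusion shows that, if
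$p\to\infty$ and $m/p\to x$, then
\begin{equation}\label{rho}
\frac{\mu_p(m)}{p^N}\ \longrightarrow\ \rho(x)=\frac1{N!}\sum_{i=0}^{N+1}
(-1)^i\binom{N+1}i\max(x-i,0)^N\,.
\end{equation}
The function $\rho$ is continuous and vanishes outside $(0,N+1)$. Replacing
each exponent $e$ by $p-1-e$ shows that $\rho(x)=\rho(N+1-x)$. Euler's formula
for the numbers $a_j$ says that $\rho(j)=a_j/N!$ for $j=1,\dots,N$.

\begin{lem}\label{count}
Let $\fa\supset(s)$ be an ideal sheaf on $P$, and let
$I=\bigoplus_mH^0(P,\fa^{[p]}(m))\subset S$. Then $I$ is stable under all the
derivations $\partial/\partial z_i$, and
$$\dim\big(I/(s^p)\big)_{pd+m}\ \le\ \sum_{j\in\mathbb Z}
\mu_p\big(m+(N+1-j)p\big)\,\lambda_\fa(j)\,.$$
\end{lem}

\begin{proof}
A form belongs to $I$ if and only if, for each $j$, it belongs to a certain
ideal of $S[1/z_j]$ generated by $p$-th powers. Such an ideal is stable under
derivations.

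The absolute Frobenius map $F:P\to P$ is finite and flat. Hence
$\fa^{[p]}/(s^p)=F^*(\fa/(s))$, and $(I/(s^p))_{pd+m}$ embeds in
$$H^0\big(P,F^*(\fa/(s))\otimes\cO(pd+m)\big)=
H^0\big(P,(\fa/(s))\otimes F_*\cO(pd+m)\big)\,.$$
The monomials with exponents less than $p$ form a basis of $S$ over $S^p$.
Therefore $F_*\cO(pd+m)$ is a sum of line bundles, in which $\cO(i)$ occurs
$\mu_p(pd+m-ip)$ times. Now put $i=d-N-1+j$.
\end{proof}

The next lemma is a version of Fedder's calculation \cite{Fe}.

\begin{lem}\label{cartier}
Let $\nu:Y\to X$ and $Z$ be as in \S\ref{adj}, with $Y$ smooth. Then
$s^{p-1}\fa_{pZ}\subset\fa_Z^{[p]}$.
\end{lem}

\begin{proof}
Let $C$ be the Cartier operator on rational forms of the top degree. In any
$p$-basis $y_1,\dots,y_r$ it sends $\sum_\alpha y^\alpha f_\alpha^p\,dy$,
where $0\le\alpha_i<p$, to $f_{(p-1,\dots,p-1)}\,dy$. This formula shows that
on $Y$ it maps $\omega_Y(-pZ)$ to $\omega_Y(-Z)$. Applied to a $p$-basis of
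the local ring of $P$ along $X$ which contains $s$, it shows that $C$ commutes
with $\Res$.

We work in a standard affine chart. For $g\in\fa_{pZ}$ write
$s^{p-1}g=\sum_\alpha x^\alpha g_\alpha^p$ with $0\le\alpha_i<p$. Then
$$\frac{g_\alpha\,dx}s=
C\Big(x_1^{p-1-\alpha_1}\cdots x_N^{p-1-\alpha_N}\ \frac{g\,dx}s\Big)\,.$$
The residue of the form in brackets is a section of $\omega_Y(-pZ)$. So the
residue of the left side is a section of $\omega_Y(-Z)$, which means that
$g_\alpha\in\fa_Z$.
\end{proof}

We pass from $\CC$ to characteristic $p$ in the usual way. Finitely many
varieties, morphisms, coherent sheaves and sections are defined over a
finitely generated subring $R\subset\CC$. After inverting one element of $R$
we may assume that they are flat over $R$, and that finitely many prescribed
constructible properties hold in all the geometric fibres. Among these are the
dimensions of finitely many cohomology groups of coherent sheaves on
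projective varieties. For almost all primes $p$ there is a homomorphism
$R\to k=\overline{\mathbb F}_p$. We call the corresponding fibre a
\emph{reduction modulo $p$}. The ring $R$ is always fixed before $p$ tends to
infinity.

\section{Normal varieties}

\begin{tm}\label{normal}
Let $Y$ be a normal complex projective variety of dimension $n$, let $H$ be
very ample, and let $X\subset P$ be a general projection of $Y$. Then
$$\Delta(X)\ \le\ \sum_{j=1}^{n+1}a_j\,h^0(K_Y+jH)\,.$$
\end{tm}

\begin{proof}
Let $\fa=I_\Sigma$. Define $s,\Sigma,U,u,v$ over a ring $R$ as above. We may
assume that $U_R$ is \'etale over $\mathbb A^N_R$, that
$(u,v):U_R\to\mathbb A^2_R$ is smooth, and that $\fa\,\cO_{U_R}=(u,v)$. We may
also assume that in every reduction the scheme $\Sigma_k$ is reduced, the
image of $U_k$ meets all its components, and the numbers $\lambda_\fa(j)$ for
$0\le j\le N+1$ are the same as over $\CC$. Define $W_q(k)$ by the same
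formula as $W_q$.

We claim that
\begin{equation}\label{semi}
\dim W_q(k)\ge\dim W_q\qquad\text{for every }q\text{ and every reduction.}
\end{equation}
Both spaces are kernels of maps obtained by base change from
$$R[z_0,\dots,z_N]_{qd}\longrightarrow\cO(U_R)/(u^q,v^q)\,.$$
The source is free of finite rank. The target is smooth over
$R[u,v]/(u^q,v^q)$, so it is flat over $R$ for every $q$. In a flat module
over a local ring, elements which are linearly independent modulo the maximal
ideal are linearly independent. Hence the rank of our map over $k$ is at most
its rank over $\CC$. This proves \eqref{semi}.

Now take a reduction modulo $p$ and put $q=p$. On $U_k$ we have
$(u^p,v^p)=\fa^{[p]}$. So an element of $W_p(k)$ vanishes in
$\cO_P/\fa^{[p]}$ at all the generic points of $\Sigma_k$. The sheaf
$\cO_P/\fa^{[p]}=F^*\cO_{\Sigma_k}$ has no embedded points, because
$\Sigma_k$ is reduced and $F$ is finite and flat. Therefore
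$W_p(k)\subset H^0(P,\fa^{[p]}(pd))$. By \eqref{semi} and Lemma \ref{count}
with $m=0$,
$$\dim W_p-1\ \le\ \sum_{j=0}^{N+1}\mu_p\big((N+1-j)p\big)\,\lambda_\fa(j)\,.$$
Every number in this inequality can be computed over $\CC$. There
$\lambda_\fa(j)\le h^0(K_Y+jH)$, by Lemma \ref{node} and \eqref{lambda}.
Multiply by $N!/p^N$ and let $p\to\infty$. Proposition \ref{many} and
\eqref{rho} give the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $h_j=h^0(K_Y+jH)$. These numbers do not decrease with $j$, and
$h_{n+1}>0$ by Theorem \ref{normal}. A nonzero section of $K_Y+(n+1)H$ does
not vanish on a general hyperplane section, so $h_n<h_{n+1}$. Since
$a_{n+1}=1$, we get
\begin{equation}\label{absorb}
\Delta(X)\le(n+1)!\,h_{n+1}-\big((n+1)!-1\big)\le(n+1)!\,h_{n+1}-n\,.
\end{equation}
Now apply Proposition \ref{betti} with $m=n$. The optimality of the constant
is shown in Example \ref{hyp}.
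\end{proof}

\begin{cor}\label{genera}
Let $Y_i$ be a general linear section of $Y$ of dimension $i$, with $Y_n=Y$
and $h^0(K_{Y_0})=H^n$. Then
$$\dim IH^*(Y)\le(n+1)!\sum_{i=0}^n\binom{n+1}{i+1}h^0(K_{Y_i})\,.$$
\end{cor}

\begin{proof}
The sections $Y_i$ are normal. Taking residues along $Y_{i-1}$ gives
$$h^0(K_{Y_i}+jH)\le h^0\big(K_{Y_i}+(j-1)H\big)+
h^0\big(K_{Y_{i-1}}+(j-1)H\big)\,,$$
where the last term is absent for $i=0$. Iterating, we get
$h_{n+1}\le\sum_i\binom{n+1}{i+1}h^0(K_{Y_i})$.
\end{proof}

\begin{re}
If $Y$ has rational singularities, then so have the sections $Y_i$, and
$h^0(K_{Y_i})\le\dim IH^i(Y_i)$ by \cite{We}. Together with the last proof,
Proposition \ref{betti} and \eqref{absorb}, this gives a comparison in both
directions:
$$2^{-n-1}\,h_{n+1}\ \le\ \max_{0\le i\le n}\dim IH^*(Y_i)\ \le\
(n+1)!\,h_{n+1}\,.$$
\end{re}

\section{Square-integrable residues}

Now $X\subset P$ is an arbitrary irreducible complex hypersurface and
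$\nu:Y\to X$ is a projective resolution. By \cite{We} the sections of
$\nu_*\omega_Y$ are the locally square-integrable residues. This condition
cannot be checked in codimension one, so the previous argument does not apply.
Instead we produce elements of a Frobenius power by differentiation.

Let $\widehat Y\subset Y\times\check P$ be the closure of the graph of the
Gauss map, which is given by $(s_0:\dots:s_N)$. It maps birationally onto
$\Lambda_X$. We keep the same letters for classes pulled back to $\widehat Y$.
Thus $\zeta=H+\check h$ is nef and $\zeta^n=\sum_i\binom ni\delta_i$. The
inequality of Theorem \ref{plucker} is the case $D=0$ of the following one.

\begin{tm}\label{twisted}
For every nef divisor $D$ on $Y$
$$\sum_{i=0}^n\binom{n+1}{i+1}D^{n-i}\zeta^i\ \le\
\sum_{j=1}^{n+1}a_j\,h^0(K_Y+D+jH)\,.$$
\end{tm}

\begin{proof}
We first approximate $D$ by a system of polynomials. Since $H$ is big, we can
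write $D\sim m_0H-Z$ with $m_0>0$ and $Z$ effective. We can also write
$H\sim_{\mathbb Q}H'+E$, where $H'$ is an ample and $E$ is an effective
$\mathbb Q$-divisor. The ring $\bigoplus_{i\ge0}H^0(Y,iH)$ is a finite
birational extension of $S/(s)$. Fix a nonzero homogeneous $\phi\in S/(s)$
which multiplies it into $S/(s)$.

Let $t>0$ be a small rational number and let $r$ be a sufficiently divisible
integer. Then $A=r(D+tH')$ is very ample and
$$A+rtE+rZ\ \sim\ r(m_0+t)H\,.$$
Multiply a basis of $H^0(Y,A)$ by the equation of $rtE+rZ$ and by $\phi$. We
obtain forms $f_0,\dots,f_l\in S_e$, where $e=r(m_0+t)+\deg\phi$. Their
pull-backs to $Y$ vanish on $rZ$, and their ratios define the embedding given
by $|A|$. Put
$$\tau=\frac er-m_0=t+\frac{\deg\phi}r\,.$$
We may assume that $0<\tau<1$.

Let $B_{j,w}\subset S/(s)$ be the span of the products
$$z^\alpha\,s_0^{\beta_0}\cdots s_N^{\beta_N}\,f^\gamma\,,\qquad
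|\alpha|=|\beta|=j\,,\quad|\gamma|=w\,.$$
The algebra $B=\bigoplus B_{j,w}$ is the bihomogeneous coordinate ring of
$\widehat Y$, embedded in a product of two projective spaces by the products
$z_is_{i'}$ and by the forms $f_i$. So, when both $j$ and $w$ are large,
\begin{equation}\label{hilbert}
\dim B_{j,w}=\frac{(j\zeta+wA)^n}{n!}+O\big((j+w)^{n-1}\big)\,.
\end{equation}

Next we define these data over a ring $R$. We may assume that in every
reduction $X$ is integral, $Y$ is smooth and connected, $\nu$ is birational,
$Z$ is an effective divisor, and the forms $f_i$ vanish on $rZ$. We may also
assume that $h^0(K_Y+D+jH)$ is unchanged for $0\le j\le N+2$.

We need in addition that all the numbers $\dim B_{j,w}$ are unchanged. For
this we use generic freeness in the form of \cite[Lemma 8.1]{HR}: if
$B_R\subset T_R$ are finitely generated $R$-algebras, then $B_R$ and $T_R/B_R$
become free $R$-modules after inverting one nonzero element of $R$. Take for
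$T_R$ the polynomial ring over $R[z]/(s)$ in two variables, which record $j$
and $w$. Take for $B_R$ the subalgebra defined as $B$ was. Then the graded
pieces of $B_R$ are projective, and $B_R\otimes k\to T_R\otimes k$ is
injective for every field $k$ over $R$. This is what we need.

Take a reduction modulo a large prime $p$ and put $w=\lceil p/r\rceil$. Let
$I$ be the ideal of Lemma \ref{count} for $\fa=\fa_Z$. Choose $i$ with
$s_i\ne0$. For $|\gamma|=w$ the form $g=s_if^\gamma$ belongs to $\fa_{pZ}$,
because $s_i\in\fa_0$ and $rw\ge p$. By Lemma \ref{cartier} we have
$s^{p-1}g\in I$. Since $I$ is stable under derivations, it contains all the
forms
$$z^\alpha\,\partial^\beta(s^{p-1}g)\,,\qquad|\alpha|=|\beta|=j\le p-1\,.$$
Each of them has degree $pd+ew-1$. Modulo $s^{p-j}$ it is equal to
$$(p-1)(p-2)\cdots(p-j)\ s^{p-1-j}\,s_i\cdot
z^\alpha\,s_0^{\beta_0}\cdots s_N^{\beta_N}\,f^\gamma\,.$$
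The numerical factor is nonzero in $k$, and $s_i$ is nonzero in the domain
$S/(s)$. Filter $(I/(s^p))_{pd+ew-1}$ by the order of vanishing along $X$. We
have shown that the graded piece of order $p-1-j$ contains a copy of
$B_{j,w}$. Lemma \ref{count}, with the index shifted by $m_0$, and
\eqref{lambda} now give
$$\sum_{j=0}^{p-1}\dim B_{j,w}\ \le\ \sum_j
\mu_p\big(ew-1+(N+1-j-m_0)p\big)\,h^0(K_Y+D+jH)\,.$$
The argument of $\mu_p$, divided by $p$, tends to $N+1-j+\tau$. In particular,
for large $p$ only the terms with $0\le j\le N+2$ occur, and both sides can be
computed over $\CC$. Multiply by $N!/p^N$ and let $p\to\infty$. By
\eqref{hilbert} and \eqref{rho},
$$N\int_0^1\Big(x\zeta+\frac Ar\Big)^n dx\ \le\
N!\sum_j\rho(j-\tau)\,h^0(K_Y+D+jH)\,.$$
Finally let $t\to0$ and $r\to\infty$. Then $\tau\to0$ and $A/r\to D$. The left
side tends to $\sum_i\binom{n+1}{i+1}D^{n-i}\zeta^i$, and $N!\,\rho(j-\tau)$
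tends to $a_j$ for $1\le j\le N$ and to zero for the other $j$.
\end{proof}

\section{Volumes and the existence of holomorphic forms}

In this section $Y$ is smooth, $H$ is very ample, and $\nu:Y\to X$ is a
general projection. Let $J$ be the bundle of first order jets of $\cO(H)$. It
is globally generated and fits in the exact sequence
$$0\longrightarrow\Omega^1_Y(H)\longrightarrow J\longrightarrow\cO(H)
\longrightarrow0\,.$$
Hence $L=c_1(J)=K_Y+(n+1)H$ is nef. The push-forward of $\check h^i$ from
$\widehat Y$ to $Y$ is the $i$-th polar class of $Y$, which equals $c_i(J)$;
see \cite{Pi}. Thus $\delta_i=c_i(J)H^{n-i}$ is the number of singular members
of a Lefschetz pencil on $Y_i$. This number is given by the right side of
\eqref{class}. So $\delta_i=I\delta_i$ and $\zeta^n=\Delta(X)$.

\begin{pr}\label{siu}
There is an integer $\kappa\ge1$, depending only on $n$, such that
$\kappa\zeta-L$ is big on $\widehat Y$.
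\end{pr}

\begin{proof}
Call a numerical invariant of $(Y,H)$ \emph{bounded} if its absolute value is
at most $\zeta^n$ times a constant depending only on $n$. Since $\zeta^n\ge1$,
Proposition \ref{betti} shows that the Betti and Hodge numbers of all the
sections $Y_m$ are bounded. In particular the Euler numbers $c_m[Y_m]$ are
bounded. For $m\ge1$ the identity of Libgober and Wood \cite{LW}
$$\sum_{i=0}^m(-1)^i\binom i2\chi\big(Y_m,\Omega^i_{Y_m}\big)=
\frac{m(3m-5)}{24}\,c_m[Y_m]+\frac1{12}\,c_1c_{m-1}[Y_m]$$
then shows that $c_1c_{m-1}[Y_m]$ is bounded.

Put $e_m=c_m(Y)H^{n-m}$ and $e'_m=c_1(Y)c_{m-1}(Y)H^{n-m}$. By adjunction
$c(Y_m)$ is the restriction of $c(Y)(1+H)^{m-n}$. Hence the differences
$c_m[Y_m]-e_m$ and $c_1c_{m-1}[Y_m]-e'_m$ are universal linear combinations of
the numbers $e_i,e'_i$ with $i<m$. By induction all $e_m$ and $e'_m$ are
bounded.

The class $c_i(J)$ is a universal linear combination of the classes
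$c_m(Y)H^{i-m}$, and $L=(n+1)H-c_1(Y)$. Therefore
$$L\,\zeta^{n-1}=\sum_{i=0}^{n-1}\binom{n-1}i\,L\,c_i(J)\,H^{n-1-i}$$
is a universal linear combination of the numbers $e_m,e'_m$, and it is
bounded. Choose $\kappa$, depending only on $n$, with
$nL\zeta^{n-1}<\kappa\zeta^n$. Siu's criterion \cite[Theorem 2.2.15]{La} says
that for nef divisors $A$ and $B$ the inequality $A^n>nA^{n-1}B$ implies that
$A-B$ is big. We apply it to $A=\kappa\zeta$ and $B=L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{volume}]
The volume of a nef divisor is its top self-intersection, and adding a big
divisor does not decrease the volume. So for $M=L+D$ Proposition \ref{siu}
gives
$$M^n\le(\kappa\zeta+D)^n\le\kappa^n(\zeta+D)^n\,.$$
Since $\binom ni\le\binom{n+1}{i+1}$, Theorem \ref{twisted} gives
$(\zeta+D)^n\le(n+1)!\,h^0(M)$. This proves the first part with
$C_n=\kappa^n(n+1)!$.

For the second part put $C'_n=2n(n+1)C_n$ and $t=C'_n(l+1)$. By assumption
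$K_Y+D$ is big and $M-tH$ is pseudo-effective. As $M$ is nef and big, the
integer $\sigma=M^{n-1}H$ satisfies
$$1\le\sigma\le M^n/t\,.$$
The divisor $M=K_Y+nH+(H+D)$ is base point free, by Kodaira vanishing and
Castelnuovo--Mumford regularity \cite[\S1.8]{La}. If $n\ge2$, the complete
linear system of $M|_{Y_{n-1}}$ maps $Y_{n-1}$ onto a nondegenerate variety of
dimension $n-1$ and degree at most $\sigma$. Hence
$$h^0(Y_{n-1},M)\le\sigma+n-1\le n\sigma\,,$$
and for $n=1$ this is obvious. The same bound holds for $h^0(Y_{n-1},M-iH)$
with $i\ge0$. We subtract $H$ from $M$ successively $n+1+l$ times, and each
step loses at most $n\sigma$ sections. Since $n+1+l\le(n+1)(l+1)$, we get
$$h^0(K_Y+D-lH)\ \ge\ \frac{M^n}{C_n}-n(n+1)(l+1)\frac{M^n}t\ =\
\frac{M^n}{2C_n}\,.$$
Finally $M^n\ge\vol(K_Y+D)>0$.

For the last assertion take $D=0$ and $l=0,1$. Then $K_Y-H$ has a section, so
$|K_Y|$ contains the very ample system $|H|$ plus a fixed divisor.
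\end{proof}

\begin{re}
All the Chern numbers of $Y$ are bounded linearly by $h^0(K_Y+(n+1)H)$ as
well. They are universal combinations of monomials in $H$ and the classes
$c_i(J)$. Since $J$ is nef, each monomial lies between $0$ and $(L+H)^n$ by
\cite[Corollary 2.6]{DPS}. Proposition \ref{siu} gives
$(L+H)^n\le(\kappa+1)^n\zeta^n$, and Theorem \ref{plucker} bounds $\zeta^n$.
\end{re}

\section{Examples}

\begin{ex}\label{hyp}
Smooth hypersurfaces. Here $\delta_i=I\delta_i=d(d-1)^i$, so
$\Delta(X)=d^{n+1}$. For $1\le j\le n+1$ we have
$h^0(K_X+jH)=\binom{d+j-1}{n+1}$. Worpitzky's identity
$$\sum_{j=1}^{n+1}a_j\binom{d+j-1}{n+1}=d^{n+1}$$
shows that Theorems \ref{plucker} and \ref{normal} are equalities for every
$d$. As $d\to\infty$, the sum of the Betti numbers is asymptotic to $d^{n+1}$,
and $h^0(K_X+(n+1)H)$ is asymptotic to $d^{n+1}/(n+1)!$. So the constant in
Theorem \ref{main} is optimal.
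\end{ex}

\begin{ex}
Double covers. Let $Y\to\PP^n$ be the double cover branched along a smooth
hypersurface of degree $2e$, and let $H$ be the pull-back of a hyperplane. The
sum of the Betti numbers is asymptotic to $(2e)^n$, while
$h^0(K_Y+(n+1)H)=\binom{n+e}n+1$. The ratio tends to $2^nn!$, which exceeds
$(n+1)!$ for $n\ge2$. Thus Theorem \ref{main} fails if $H$ is only ample and
base point free.
\end{ex}

\begin{ex}\label{schur}
Surfaces and fourfolds. Let $X$ be a general projection of a smooth variety
$Y$. By Kodaira vanishing and Riemann--Roch, the right side minus the left
side in Theorem \ref{plucker} is a characteristic number of $(Y,H)$. For $n=2$
it equals
$$\tfrac12\big(K_Y^2-c_2(Y)+4K_YH+6H^2\big)\,,$$
which is half the number of pinch points of $X$. For $n=4$ write it as a
polynomial in $H$ and $c_i=c_i(J)$. The part which does not involve $H$ is
$$\tfrac16\big(-c_1^4+4c_1^2c_2+c_1c_3+3c_2^2-7c_4\big)\,.$$
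In the basis of Schur polynomials the Segre class occurs here with the
coefficient $-\frac16$. So already for smooth fourfolds the difference is not
a nonnegative combination of the products of Schur classes of $J$ with powers
of $H$. It would be interesting to know what it counts.
\end{ex}

\end{document}
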